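\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newcommand{\Pl}{\mathtt{P}}
\newcommand{\Rl}{\mathtt{R}}

\title{Map Folding Is NP-Complete, Even with Three Rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is $\mathsf{NP}$-complete to decide whether a $3\times n$ grid of squares, with every crease labeled as a mountain or a valley, folds flat. This settles Edmonds' map folding problem, at the smallest number of rows not covered by known polynomial algorithms. We also sharpen Eppstein's $(p!)^{O(w)}n^2$ time bound for flat folding, where $p$ is the ply and $w$ is the treewidth of the cell adjacency graph. We reduce it to $(p!)^{O(w)}n\log n$, and we show that under the exponential time hypothesis the factor $(p!)^{\Theta(w)}$ is optimal for paper that may have holes.
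\end{abstract}

\section{Introduction}

Testing whether a crease pattern folds flat is $\mathsf{NP}$-complete~\cite{BH,Box}. The known reductions spread a circuit across the folded paper, with only a few layers at each point. At the other extreme is \emph{map folding}, posed by Edmonds in 1997 (see~\cite{Arkin,ADHL}). Here a rectangle is divided into unit squares and each interior grid edge is labeled as a mountain or a valley. All squares land in one stack, and the only question is how to order them.

Map folding takes polynomial time for one row~\cite{Arkin} and for two rows~\cite{Morgan}. It also does for any number of rows if the paper must be folded along one line at a time~\cite{Arkin}. The closest hardness results that we know concern a relaxation, upward book embedding with a prescribed page for each edge. Akitaya, Demaine, Hesterberg, and Liu~\cite{ADHL} proved it $\mathsf{NP}$-complete when there are four pages, each a matching, as there are for maps. Da Lozzo, Frati, and Rutter~\cite{DFR} recently proved it $\mathsf{NP}$-complete for two unrestricted pages. The graphs in these reductions are not grids.

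Eppstein~\cite{Epp23,Epp25} showed that a pattern with $n$ creases can be tested in time $(p!)^{O(w)}n^2$. The \emph{ply} $p$ is the largest number of overlapping layers, and $w$ is the treewidth of a graph describing the folded shape. He also showed that, under the exponential time hypothesis (ETH), patterns of bounded ply need time exponential in $w$. He left open whether the dependence on ply is necessary, observing that maps have $w=1$. We prove the following:
\begin{itemize}
\item Map folding is $\mathsf{NP}$-complete for every fixed number of rows greater than two (Theorem~\ref{thm:map}). Thus, unless $\mathsf{P}=\mathsf{NP}$, the dependence on ply cannot be made polynomial, even for rectangular paper and treewidth one.
\item Flat foldability can be tested in time $(p!)^{O(w)}n\log n$ (Theorem~\ref{thm:fast}).
\item Under ETH, there is an $\varepsilon>0$ for which time $(p!)^{\varepsilon w}n^{O(1)}$ is impossible, even at bounded treewidth (Theorem~\ref{thm:eth}).
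\end{itemize}
The last result uses paper with holes. For rectangular paper of treewidth one we obtain only the weaker bound of Corollary~\ref{cor:eth}, which we do not claim to be tight.

\section{Preliminaries: Flat foldings and maps}

We use the model of~\cite{Epp25}. The paper is a polygon, possibly with holes, and $n$ counts its creases and boundary edges. Reflecting across each crease determines where every point of the paper lands. The images of the creases and boundary edges form the \emph{arrangement}, whose faces are \emph{cells}. The \emph{ply} is the largest number of layers over a cell. The \emph{cell adjacency graph} joins every two cells that share an edge, including cells with no layers.

\begin{lemma}[Eppstein~\cite{Epp23,Epp25}]
\label{lem:model}
A pattern whose reflections are consistent folds flat if and only if the layers over each cell can be ordered so that, at each edge of the arrangement:
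\begin{enumerate}
\item[(i)] two layers that continue across the edge have the same order on both sides;
\item[(ii)] no continuing layer lies between two layers joined by a crease at this edge;
\item[(iii)] two pairs of layers in the same cell, each joined by a crease at this edge, do not alternate;
\item[(iv)] each pair joined by a labeled crease has the order that its label prescribes.
\end{enumerate}
\end{lemma}

For maps this gives a well-known description~\cite{ADHL,NW}. Each crease lands on one of the four sides of a unit square. Successive horizontal grid lines land alternately on the north and south sides, and successive vertical lines on the east and west sides. A label says which of the two squares at a crease is lower, and either choice can be prescribed. We write $x<y$ when square $x$ is below square $y$. A crease $xy$ \emph{covers} the squares strictly between its ends $x$ and $y$. A \emph{folding} is a linear order of the squares that obeys the labels and the following rule:
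\begin{quote}
A crease that covers one end of another crease on the same side covers both of its ends.
\end{quote}
The \emph{east partner} and \emph{west partner} of a square are its neighbors across its east and west creases.

\section{Map folding}

Our map consists of long accordions, called strands, that run back and forth and are nested in one another. The pleats of the first accordion act as a row of tokens. Each later strand must follow the pleats of the previous one, but for each clause one strand has to drop a token, chosen from a short list. A special strand, the guard, marks some tokens in a way that encodes a truth assignment. It wraps around all the other strands and prevents the marked tokens from being dropped.

\subsection{Strands}

Name the three rows $a,b,c$. Creases between $a$ and $b$ are north, and creases between $b$ and $c$ are south. A \emph{strand} is specified by a word of length $L$ over the letters $\Pl$ (plain) and $\Rl$ (reversed). It has columns $0,\dots,2L$, with squares $a_h,b_h,c_h$ in column $h$. Letter $j$ describes columns $2j-2,2j-1,2j$. The first two of these are joined by east creases and the last two by west creases. Abbreviating their indices to $0,1,2$, we label the creases of the two kinds of strand as follows.
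\[
\begin{array}{c|c|c}
&\text{ordinary strand}&\text{guard}\\ \hline
\text{both letters}&a_0<b_0<b_1<a_1<a_2<b_2&b_0<c_0<c_1<b_1<b_2<c_2\\
\Pl&b_0<c_0<c_1<b_1<b_2<c_2&b_0<a_0<a_1<b_1<b_2<a_2\\
\Rl&b_2<c_2<c_1<c_0&b_2<a_2<a_1<a_0
\end{array}
\]
Each displayed inequality is the label of a crease, and the other labels are those implied by transitivity. Consecutive letters agree on their common column.

The \emph{free row} is the one that depends on the letters: $c$ in an ordinary strand and $a$ in the guard. The \emph{finger} of letter $j$ is its east crease in the free row. Its \emph{pocket} is the set of squares covered by $b_{2j-2}b_{2j-1}$. The labels imply the following.

\begin{observation}
\label{obs:basic}
In any strand, row $b$ is increasing, so the pockets are disjoint. The finger of each $\Pl$ lies in its own pocket. All squares of the free row in columns $2j$ and later lie above $b_{2j}$.
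\end{observation}

\subsection{Conversion from satisfiability}

Consider a CNF formula with variables $x_0,\dots,x_{\nu-1}$ and $m$ clauses, in which each clause has at most three literals and each literal occurs at most twice. There is a linear-size reduction from 3SAT to this case~\cite{Tovey}. Set
\[
u=4m,\qquad B=10u\nu,\qquad N=2B+8u\nu .
\]
With $o_v=B+8uv$, the \emph{zone} of the literal $x_v$ is the integer interval $(o_v+u,o_v+2u]$, and the zone of $\bar x_v$ is $(o_v+6u,o_v+7u]$. Divide each zone into two \emph{slots} of the form $[q-m,q+m)$, and give each occurrence of its literal a different slot. Let $S_t$ be the set of centers $q$ of the slots of clause $t$. Define
\[
V_0=\emptyset,\qquad V_t=V_{t-1}\cup(V_{t-1}-1)\cup(S_t-1)\quad(1\le t\le m).
\]
Then $V_t$ lies within the slots of the first $t$ clauses. In particular,
\begin{equation}
\label{eq:V}
V_t\subseteq(B,B+8u\nu],\qquad |V_t|\le 2u\nu,\qquad q-1,q\notin V_{t-1}\ \text{ for }q\in S_t .
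\end{equation}
Form the word $X_t$ from $\Pl^{N-t}$ by inserting an $\Rl$ after the $i$th $\Pl$ for each $i\in V_t$, and then appending $\Rl\Pl\Pl$. No two of its $\Rl$'s are adjacent.

There are ordinary strands $0,\dots,k$, where $k=2m+2$. Strands $0$ and $1$ have the word $\Pl^{N+2}$. For $0\le t\le m$, strand $2t+2$ has the word $X_t$, and so does strand $2t+3$ if $t<m$. The guard has the word
\[
\Rl\,\Pl^{B-1}\,\bigl(\Rl^{2u}\,\Pl^{6u}\,\Rl^{2u}\bigr)^{\nu}\,\Pl^{T},
\]
where $T$ is $N+3$ plus the total number of columns in the ordinary strands. We mark the squares of strand $s$ by a superscript $s$, and those of the guard by a hat.

From left to right, the map consists of the guard and then strands $0,\dots,k$. Columns are numbered from left to right in the even strands, and from right to left in the guard and the odd strands. Thus strands $s$ and $s+1$ meet at their last columns, in east creases, when $s$ is even. They meet at their columns $0$, in west creases, when $s$ is odd. The guard meets strand $0$ at column $0$, in west creases. We label these \emph{junctions} by
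\[
a^s<a^{s+1},\quad b^{s+1}<b^s,\quad c^s<c^{s+1};\qquad\qquad
a^0<\hat a,\quad b^0<\hat b,\quad \hat c<c^0 .
\]
This labels every crease of a map with three rows and $O(m^3)$ columns.

\subsection{Folding a satisfiable instance}

We build a folding one pleat at a time. A \emph{block} is a set of squares that are consecutive in a folding.

\begin{lemma}
\label{lem:insert}
In a folded map made of strands, choose at most one even column from each strand. Suppose that the squares of these columns are partitioned into a main block $Q$, containing all that are not in free rows, and at most two other blocks. Suppose that each other block lies in a single row, and that these rows are different. At each chosen column, insert a $\Pl$ if its free square is in $Q$ and an $\Rl$ otherwise. Then the new map folds.
\end{lemma}

\begin{proof}
Each chosen column becomes three columns, which we call copies $0,1,2$. In the order, replace $Q$ by $Q_0\overline{Q_1}Q_2$ and each other block $Y$ by $Y_2\overline{Y_1}Y_0$, where a bar denotes reversal. Each $Y$ is above $Q$, so this obeys the labels.

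The old west creases attach to copy $0$, so their ends keep their relative order. The new west creases form nested families inside the blocks $\overline{Q_1}Q_2$ and $Y_2\overline{Y_1}$, which contain no end of an old west crease. The east side is symmetric, with the old creases attached to copy $2$.

Now consider the north or south side. A crease inside $Q$ covers no end of a crease leaving $Q$ on that side, and the same holds in each copy. The creases leaving $Q$ all go to one block $Y$, so they are nested. Their copies are nested too, since the copies of $Q$ and of $Y$ appear in opposite orders. Any remaining crease covers each block entirely or not at all, so its relation to these creases is unchanged.
\end{proof}

\begin{lemma}
\label{lem:complete}
If the formula is satisfiable, the map folds.
\end{lemma}

\begin{proof}
Fix a satisfying assignment. We first group the letters into classes that will be inserted together. Match the $N+2$ letters of strand $0$, in order, with these letters of the guard: its first $B$ letters; from the factor for $x_v$, the prefix $\Rl^{2u}\Pl^{6u}$ if $x_v$ is true and the suffix $\Pl^{6u}\Rl^{2u}$ if it is false; and the first $B+2$ letters of the final run. Every position in the zone of a true literal is matched with an $\Rl$.

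Next match the letters of each ordinary strand with letters of the following one. Equal words are matched identically, and $\Pl^{N+2}$ is matched with the $\Pl$'s of $X_0$. To pass from $X_{t-1}$ to $X_t$, choose $q\in S_t$ belonging to a true literal and change the $q$th $\Pl$ to an $\Rl$. By~\eqref{eq:V} this creates no adjacent $\Rl$'s. By the definition of $V_t$, inserting further $\Rl$'s then gives $X_t$. The changed letter descends from a position in $[q,q+t-1]$ of strand $0$. That position is in the slot of $q$, so it is matched with an $\Rl$ of the guard. The classes are the sets of letters connected by these matchings.

Start with all words empty, so that each strand is one column, and use the order
\begin{equation}
\label{eq:base}
a^0<\dots<a^k<b^k<\dots<b^0<\hat b<\hat c<c^0<\dots<c^k<\hat a .
\end{equation}
The north creases are nested or disjoint, and the south creases are nested. Every junction crease joins consecutive squares, except for $a^0\hat a$, which joins the two extremes. So this is a folding. Append the unmatched $\Pl$'s at the end of the guard, putting each new column on top of everything, in the reverse order of the previous column. This creates no crossing.

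Now use Lemma~\ref{lem:insert} to insert the remaining classes, one kind after another.
\[
\begin{array}{c|l|c|c|c}
&\text{letters in ordinary strands}&\text{guard}&\text{main block}&\text{other blocks}\\ \hline
1&\Pl\text{ in all}&\Pl&a^0\dots\hat a&\\
2&\Pl\text{ in all}&\Rl&a^0\dots c^k&\hat a\\
3&\Pl\text{ before strand }s,\ \Rl\text{ from }s\text{ on}&\Rl&a^0\dots c^{s-1}&c^s\dots c^k;\ \ \hat a\\
4&\text{none before strand }s,\ \Rl\text{ from }s\text{ on}&\text{none}&a^s\dots b^s&c^s\dots c^k\\
5&\text{none}&\Rl&\hat b\,\hat c&\hat a
\end{array}
\]
We must check that these sets are blocks when they are used. During the first stage, each set of corresponding even columns forms a block ordered as in~\eqref{eq:base}. During the second stage this remains true except that $\hat a$ may be separated from the rest. The classes of kinds 3 and 4 correspond to the $\Rl$'s of $X_m$. No two of these are adjacent, so each is inserted at a different set of columns. Finally, no insertion separates $\hat b$ from $\hat c$.
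\end{proof}

\subsection{Hooks}

For the converse, fix an arbitrary folding of the map. A \emph{tube} is a pair of rows $(\alpha,\beta)$ of a strand with $L$ letters such that
\[
\alpha_0<\beta_0<\beta_1<\alpha_1<\alpha_2<\beta_2<\dots<\alpha_{2L}<\beta_{2L}.
\]
Its \emph{gate} $G_h$ is the set of squares strictly between $\alpha_h$ and $\beta_h$.

\begin{observation}
\label{obs:tube}
For $1\le i\le L$, the set $G_{2i-2}\cup G_{2i-1}$ is closed under taking east partners, and $G_{2i-1}\cup G_{2i}$ is closed under taking west partners. In particular, for $0<h<2L$, the partners of a square in $G_h$ lie in $G_{h-1}\cup G_h\cup G_{h+1}$.
\end{observation}

\begin{proof}
Each set consists of the squares between two nested creases on the side in question.
\end{proof}

We compare strand $s+1$ with the tube $(a^s,b^s)$, and the guard with the tube $(b^0,c^0)$. In either case, let $y$ be row $b$ of the strand being compared and let $z$ be its free row. If its letter $j$ is a $\Pl$, we say that $j$ \emph{hooks} letter $i$ of the tube when
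\[
\alpha_{2i-2}<y_{2j-2}<\beta_{2i-2}<z_{2j-2}<z_{2j-1}<\beta_{2i-1}<y_{2j-1}<\alpha_{2i-1}.
\]

\begin{observation}
\label{obs:hook}
Suppose that letter $j$ is a $\Pl$, that $y_{2j-2},y_{2j-1}\in G_{2i-2}\cup G_{2i-1}$, and that some end of its finger is in neither of these gates. Then $j$ hooks $i$.
\end{observation}

\begin{proof}
That end lies between $y_{2j-2}$ and $y_{2j-1}$. So these two squares are in different gates, and the end is covered by the east crease $\beta_{2i-2}\beta_{2i-1}$. This crease then covers the other end as well.
\end{proof}

The next lemma propagates hooks along a strand. Its inequalities prevent the free row from entering the tube through an open end.

\begin{lemma}
\label{lem:step}
Suppose that $j$ hooks $i$ in a tube with $L$ letters, and let $d\ge1$.
\begin{enumerate}
\item[(a)] If letter $j+d$ is a $\Pl$ and $d\le i\le L-2d+1$, then it hooks one of $i+1,\dots,i+d$, and all intervening squares of $y$ lie in gates.
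\item[(b)] If letter $j-d$ is a $\Pl$ and $2d+1\le i\le L-d+1$, then it hooks one of $i-d,\dots,i-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $j'=j+d$. Row $y$ is increasing, so by Observation~\ref{obs:tube} the $2d$ squares after $y_{2j-1}$ lie in gates with indices in $[2i-1,2i+2d-1]$. The last two are east partners, so they lie in $G_{2i'-2}\cup G_{2i'-1}$ for some $i'\le i+d$. Suppose that $z_{2j'-2}$, which is between them, lies in a gate. The index of this gate is in the same range. Walk $2d-1$ steps back along row $z$ to $z_{2j-1}$. By induction, each step starts in a gate with index between $2i-2d+1\ge1$ and $2i+4d-3\le2L-1$, and therefore ends in a gate. But $z_{2j-1}$ is in no gate. So Observation~\ref{obs:hook} shows that $j'$ hooks $i'$, and $i'>i$ because $y$ is increasing.

For (b), let $j'=j-d$ and argue in the same way. The $2d$ squares before $y_{2j-2}$ have gate indices in $[2i-2d-2,2i-2]$. The steps from $z_{2j'-1}$ to $z_{2j-2}$ would start at indices between $2i-4d\ge2$ and $2i+2d-4\le2L-2$.
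\end{proof}

\begin{lemma}
\label{lem:start}
If $s<k$ is odd, the first letter of strand $s+1$ hooks the first letter of strand $s$. If $s<k$ is even, the last letter hooks the last letter. Letter $2$ of the guard hooks letter $1$ or $2$ of strand $0$, and $\hat b_0,\hat b_1$ lie in gates.
\end{lemma}

\begin{proof}
In the first two cases, write squares of strand $s$ without superscripts and squares of strand $s+1$ with primes. At their junction the labels give $a<a'<b'<b<c<c'$.

If $s$ is odd, then $b'_0\in G_0$, so $b'_1\in G_0\cup G_1$. The square $c'_0$ is above $G_0$. It is not in $G_1$, because its west partner $c_0$ is in no gate. Observation~\ref{obs:hook} applies.

If $s$ is even, both strands have the same number $L$ of letters. The square $c'_{2L}$ is above all gates, so its west partner $c'_{2L-1}$ is in no gate of positive index. Since $b'_{2L}\in G_{2L}$, we have $b'_{2L-1}\in G_{2L-1}\cup G_{2L}$. Suppose it is in $G_{2L}$. As $b'_{2L-1}<a'_{2L}$, the east junction crease $a_{2L}a'_{2L}$ covers it, and so covers $b'_{2L-2}$. Then $c'_{2L-1}$, which is between these two, is in $G_{2L}$, a contradiction. Thus $b'_{2L-1}\in G_{2L-1}$, its east partner is in $G_{2L-2}\cup G_{2L-1}$, and Observation~\ref{obs:hook} applies.

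For the guard, the labels give $a^0_0<b^0_0<\hat b_0<\hat c_0<c^0_0$. Its first letter is an $\Rl$, so
\[
\hat c_0<\hat b_1<\hat b_2<\hat a_2<\hat a_1<\hat a_0 .
\]
A square of $G_0$ above $\hat c_0$ is covered by the west junction crease $\hat c_0c^0_0$, so its west partner is in $G_0$. Hence the last five displayed squares satisfy the last assertion of Observation~\ref{obs:tube} even when they lie in $G_0$. Starting from $\hat b_0\in G_0$, we find that $\hat b_1$ is in a gate and that $\hat b_2,\hat b_3\in G_{2i-2}\cup G_{2i-1}$ for some $i\in\{1,2\}$. If $\hat a_2$ were in one of these gates, then $\hat a_1$, $\hat a_0$, and $a^0_0$ would in turn lie in gates. But $a^0_0$ is below all gates. So letter $2$ hooks $i$.
\end{proof}

So far we have not used the rule against crossings on the south side. It supplies the following two facts.

\begin{lemma}
\label{lem:nest}
If letter $j$ of strand $s+1$ hooks letter $i$ of strand $s$, then $i$ is a $\Pl$, the finger of $i$ covers the finger of $j$, and the pocket of $j$ contains the pocket of $i$.
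\end{lemma}

\begin{proof}
With primes as before, the south crease $b'_{2j-2}c'_{2j-2}$ covers $b_{2i-2}$. It therefore covers $c_{2i-2}$, so $c_{2i-2}<c'_{2j-2}<b_{2i-1}$. This is impossible if $i$ is an $\Rl$. Likewise $c'_{2j-1}b'_{2j-1}$ covers $b_{2i-1}$, so $c'_{2j-1}<c_{2i-1}$. The containment of pockets is part of the definition of hooking.
\end{proof}

\begin{lemma}
\label{lem:empty}
In an ordinary strand, the pocket of an $\Rl$ contains no square from row $c$ of that strand.
\end{lemma}

\begin{proof}
Suppose that letter $j$ is an $\Rl$ and that $c_h$ is in its pocket. If $c_h<b_h$, then $c_h$ belongs to the finger of a $\Pl$ and lies in a different pocket. So $b_h<c_h$, which forces $h\le2j-2$. The square $c_{2j-2}$ is above the pocket, so $h<2j-2$. Then $b_h<b_{2j-2}<c_h<c_{2j-2}$, and two south creases cross.
\end{proof}

\subsection{Tokens}

Call the integers $2,\dots,N$ \emph{tokens}. In strand $0$, letter $i$ \emph{carries} token $i$. In strand $s+1$, a letter carries a token if it hooks the letter of strand $s$ that carries it. A token is \emph{dropped} by the first strand that does not carry it.

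\begin{lemma}
\label{lem:drop}
For $1\le t\le m$, strand $2t+2$ drops exactly one token $i$. This token lies in a slot of clause $t$, and the pocket of letter $i$ of strand $0$ is contained in the pocket of an $\Rl$ of strand $2t+2$. No other strand drops a token.
\end{lemma}

\begin{proof}
If $s$ is even, strands $s$ and $s+1$ have the same word. Start at their last letters and apply Lemma~\ref{lem:step}(b) to consecutive $\Pl$'s, with $d\le2$. Its inequalities hold down to letter $2$, since each $\Rl$ has at least three letters before it and two after it. Only a $\Pl$ can be hooked, so each $\Pl$ at a position $j\ge2$ hooks $j$. Between strands $1$ and $2$, Lemma~\ref{lem:step}(a) with $d=1$ shows that $j$ hooks $j$ for $j\le N$.

Now compare the words $X_{t-1}$ of strand $2t+1$ and $X_t$ of strand $2t+2$. Start at their first letters and apply Lemma~\ref{lem:step}(a) to consecutive $\Pl$'s of $X_t$. This is allowed as long as the current hooked letter precedes the final $\Rl$ of $X_{t-1}$. Each step either advances to the next letter of $X_{t-1}$ or skips one letter. A skip occurs only across an $\Rl$ of $X_t$. In a skip, row $y$ advances three gates in three steps, so the pocket of this $\Rl$ contains the pocket of the skipped letter. By Lemma~\ref{lem:nest}, every $\Rl$ of $X_{t-1}$ is skipped, and a skipped $\Pl$ is not adjacent to an $\Rl$.

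In particular, the $(N-t+1)$st $\Pl$ of $X_{t-1}$, which precedes the final $\Rl$, is hooked. If $e$ earlier $\Pl$'s were skipped, it is hooked by the $r$th $\Pl$ of $X_t$, where $r=N-t+1-e$. The next step must be a skip, so this $\Pl$ is followed by an $\Rl$. By~\eqref{eq:V} we have $e\le2u\nu+1$, so $r>B+8u\nu$ and $r\notin V_t$. Hence $r=N-t$ and $e=1$.

Let the skipped $\Pl$ be the $q$th. Then $q-1\in V_t$, while $q-1,q\notin V_{t-1}$. By the definition of $V_t$, we have $q\in S_t$. By induction $t-1$ tokens were dropped earlier, so the skipped letter carries a token in $[q,q+t-1]$, within the slot of $q$. The containment of pockets follows from Lemma~\ref{lem:nest}.
\end{proof}

\subsection{The guard}

Call token $i$ \emph{marked} if a letter of the guard hooks letter $i$ of strand $0$.

\begin{lemma}
\label{lem:marks}
The successive $\Pl$'s of the guard hook increasing letters of strand $0$, until one hooks the last letter. No two unmarked tokens differ by an amount in $[4u,6u]$.
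\end{lemma}

\begin{proof}
Start from Lemma~\ref{lem:start} and apply Lemma~\ref{lem:step}(a) to consecutive $\Pl$'s, with $L=N+2$. Steps with $d=1$ are allowed until the last letter is hooked. At any other step, $d\le4u+1$ and $B-1\le i\le B+10u\nu=2B$, so again $d\le i\le L-2d+1$. Each run of $\Rl$'s skips at most $4u$ tokens, and between two such runs at least $6u$ consecutive tokens are marked.
\end{proof}

Informally, the guard reaches beyond all the other strands, so row $c$ of those strands is trapped between rows $a$ and $b$ of the guard. It must therefore enter every pocket that the guard's fingers mark. We prove this by counting crossings modulo two.

\begin{lemma}
\label{lem:guard}
No marked token is dropped.
\end{lemma}

\begin{proof}
By a \emph{$c$-square} we mean a square in row $c$ of an ordinary strand. Letters $2$ and $3$ of every ordinary strand carry tokens $2$ and $3$. By Lemma~\ref{lem:nest} and Observation~\ref{obs:basic}, it follows that $c^s_h\le c^0_3$ for $h\le3$ and $c^s_h\ge c^0_4$ for $h\ge4$. Thus no $c$-square lies between $a^0_4$ and $b^0_4$.

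For an even column $h$ of the guard, let $\Sigma_h$ consist of the two paths of creases along rows $a$ and $b$ that run from column $4$ of strand $0$, across the junction, to column $h$ of the guard. Let $\Gamma_h$ be the set of squares between $\hat b_h$ and $\hat a_h$. A path covers a square not on it an odd number of times exactly when the square lies between the ends of the path. Therefore a $c$-square is covered by an odd number of creases of $\Sigma_h$ exactly when it lies in $\Gamma_h$. Let $E_h(z)$ count the east creases of $\Sigma_h$ that cover $z$. We claim:
\begin{quote}
$(*)$ If $z,z'$ are $c$-squares outside $\Gamma_h$, then $E_h(z)+E_h(z')$ has the parity of the number of squares of $\Gamma_h$ on the walk along row $c$ from $z$ to $z'$.
\end{quote}
To see this, give each crease of the walk the parity of the number of creases of $\Sigma_h$ on its own side that cover it. Successive creases are on opposite sides, so their parities differ exactly when their common square is in $\Gamma_h$. The first and last parities are those of $E_h(z)$ and $E_h(z')$.

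Let $C_i$ be the set covered by the finger of letter $i$ of strand $0$. These sets are disjoint, and the guard has only $4u\nu+1<B-1$ letters $\Rl$. So we can choose tokens $i_1\le B$ and $i_2>N-B$ such that neither $C_{i_1}$ nor $C_{i_2}$ contains the finger of an $\Rl$ of the guard. These tokens are outside all zones and are never dropped. For $\ell\in\{1,2\}$, let $z^s_\ell$ be the lower end of the finger that carries $i_\ell$ in strand $s$. We next show that
\begin{equation}
\label{eq:same}
E_h(z^s_\ell)=E_h(z^0_\ell)\qquad\text{for all }h\text{ and }s .
\end{equation}
For $s>0$ we have $z^s_\ell\in C_{i_\ell}$, by Lemma~\ref{lem:nest}. An east crease of $\Sigma_h$ that covers exactly one of $z^s_\ell,z^0_\ell$ therefore has one end, and hence both, in $C_{i_\ell}$. Rows $a$ and $b$ of strand $0$ avoid this set. So does row $b$ of the guard, which stays in gates until the last hook and is higher afterwards. The fingers of the guard's $\Pl$'s are in the sets $C_i$ that they hook, or are higher. Thus there is at most one candidate crease, the finger that hooks $i_\ell$.

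By the choice of $T$, the guard has more $\Pl$'s after the last hook than there are $c$-squares. One of them, say letter $j^*$, has no $c$-square in its pocket. For $h^*=2j^*-2$, the set $\Gamma_{h^*}$ lies in this pocket, so $(*)$ shows that $E_{h^*}$ has the same parity on all $c$-squares. The candidate crease, if it exists, belongs to $\Sigma_{h^*}$, so it cannot cover exactly one of $z^s_\ell,z^0_\ell$. This proves~\eqref{eq:same}.

Now suppose that strand $s$ drops a token $i$ that is hooked by letter $j$ of the guard. Then $i_1<i<i_2$. With $h=2j-2$, we have
\[
b^0_{2i-2}<\hat b_h<c^0_{2i-2}<\hat a_h<c^0_{2i-1}.
\]
So $\Gamma_h$ lies in the pocket of letter $i$ of strand $0$, and contains none of the squares $z^0_\ell,z^s_\ell$. Row $c$ of strand $0$ is increasing, so the walk from $z^0_1$ to $z^0_2$ meets $\Gamma_h$ exactly once. By $(*)$ and~\eqref{eq:same}, the walk from $z^s_1$ to $z^s_2$ meets it an odd number of times. But by Lemma~\ref{lem:drop}, $\Gamma_h$ lies in the pocket of an $\Rl$ of strand $s$. This contradicts Lemma~\ref{lem:empty}.
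\end{proof}

\subsection{NP-completeness}

\begin{theorem}
\label{thm:map}
For every fixed $r\ge3$, it is $\mathsf{NP}$-complete to decide whether an $r\times n$ map, with every crease labeled as a mountain or a valley, folds flat.
\end{theorem}

\begin{proof}
An order of the squares can be checked in polynomial time. For $r=3$ we use the map constructed above, which by Lemma~\ref{lem:complete} folds if the formula is satisfiable. Conversely, suppose that it folds. By Lemmas~\ref{lem:drop} and~\ref{lem:guard}, every clause has a literal whose zone contains an unmarked token. Tokens in the zones of $x_v$ and $\bar x_v$ differ by between $4u$ and $6u$. By Lemma~\ref{lem:marks}, at most one of these two zones contains an unmarked token. So we may make all literals with such a token true, and this satisfies the formula.

To add a row, number the columns of the whole map consecutively. Require each new square to be above its neighbor in the old last row in even columns, and below it in odd columns. Direct the creases along the new row in the same way as those along the old last row. Any folding of the larger map restricts to a folding of the smaller one. In the other direction, put each new square immediately above or below its neighbor, as required. The creases between the two rows then cover nothing, and each crease along the new row is nested directly with the corresponding old crease. No crossing is created.
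\end{proof}

The cell adjacency graph of a map is a single edge, and our maps have ply $O(m^3)$. Under ETH, 3SAT cannot be solved in time $2^{o(m)}$~\cite{IPZ}. This gives the following.

\begin{corollary}
\label{cor:eth}
Flat foldability of labeled patterns on rectangular paper is $\mathsf{NP}$-hard at treewidth one. Under ETH, these patterns cannot be tested in time $2^{o(p^{1/3})}n^{O(1)}$.
\end{corollary}

\section{Parameterized and fine-grained complexity}

We now return to general crease patterns, with ply $p\ge2$ and a cell adjacency graph of treewidth $w\ge1$.

\subsection{Near-linear time}

The factor $n^2$ in Eppstein's bound is the worst-case size of the arrangement. It cannot occur when both parameters are small. A related tension between crossings and treewidth was used in~\cite{Epp18} for drawings of $K_{3,n}$.

\begin{lemma}
\label{lem:sparse}
The arrangement has $O(pwn)$ vertices, edges, and cells.
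\end{lemma}

\begin{proof}
The treewidths of a plane graph and its dual differ by at most one~\cite{BMT}. The dual of each component of the arrangement is, up to loops and parallel edges, a minor of the cell adjacency graph. So the arrangement has a tree decomposition with bags of size at most $w+2$.

A point is interior to at most $2p$ of the $n$ segments that form the arrangement. Indeed, each such segment contributes a separate half-disk of paper to a small disk around the point, and this disk is covered at most $p$ times.

Replace each vertex in each bag by the segments that have it in their interior. The vertices interior to one segment form a path, so the bags containing that segment are connected. We obtain a tree decomposition of the graph of properly crossing pairs of segments, with bags of size at most $2p(w+2)$. That graph therefore has at most $2p(w+2)n$ edges. Every vertex of the arrangement is an endpoint or a crossing, and Euler's formula bounds the edges and cells.
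\end{proof}

\begin{theorem}
\label{thm:fast}
Flat foldability of a labeled or unlabeled crease pattern can be tested in time $(p!)^{O(w)}n\log n$, counting arithmetic operations at unit cost.
\end{theorem}

\begin{proof}
Compute and check the reflections in linear time. Construct the arrangement by a plane sweep~\cite{dBCKO}, recording the at most $2p$ segments along each edge. By Lemma~\ref{lem:sparse}, this takes time $O(p^2wn\log n)$. Traverse the cells from the outside to list their layers. For each pair of adjacent cells, tabulate the pairs of orders that satisfy Lemma~\ref{lem:model} on all their common edges. This takes time $(p!)^{O(1)}$ per edge. The rest of Eppstein's algorithm~\cite[proof of Theorem~1]{Epp25} finds a tree decomposition of width $O(w)$ and runs a dynamic program on it. Its time is $(p!)^{O(w)}$ times the size of the arrangement.
\end{proof}

\subsection{ETH-hardness}

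We use ETH in its standard form: for some $\delta>0$, 3SAT with $\nu$ variables cannot be solved in time $O(2^{\delta\nu})$~\cite{IPZ}. As is usual for slightly superexponential lower bounds~\cite{LMS}, we store $k\log_2k$ bits in a permutation of $O(k)$ objects.

\begin{lemma}
\label{lem:tracks}
Let $g\ge1$ and let $k\ge2$ be a power of two. A 3SAT instance with at most $gk\log_2k$ variables can be converted, in time polynomial in its size, $g$, and $k$, into an equivalent labeled crease pattern on a polyomino with holes, with ply at most $4k+2$ and treewidth at most $2g+4$.
\end{lemma}

\begin{proof}
Take $g$ groups, each consisting of $k$ \emph{counters} and $k-1$ \emph{markers}. Consider orderings of the groups that keep the markers of each group in a fixed order. The number of markers below a counter encodes $\log_2k$ variables. Each clause depends on at most three counters. For each way of interleaving them with the markers of their groups that falsifies the clause, record a \emph{forbidden tuple} of $g$ sequences. The $i$th sequence lists, in this interleaving, the markers and relevant counters of group $i$. There are $O(k^3)$ tuples per clause. The formula is satisfiable exactly when the groups can be ordered so that no forbidden tuple has all its sequences increasing.

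We use uncreased sheets: one for each member of a group, dividers $D_0,\dots,D_g$, and a sheet $Z$. We specify each sheet by the unit squares $(x,y)$ that it occupies after folding, in a sufficiently wide grid with columns $x\ge0$ and rows $0,\dots,2g+2$. Adjacent squares of the same sheet are joined.
\begin{itemize}
\item Row $2i$ belongs to $D_{i-1}$, to $D_i$, and to the members of group $i$, whichever of these exist. For $i\ge1$, so does the square $(0,2i-1)$. Column $0$ and row $2g+2$ belong to $Z$.
\item Each counter $e$ in group $i$ makes a \emph{detour} in three consecutive columns of its own. Their squares in row $2i-1$ are added to $D_{i-1}$, $e$, and $D_i$, and their middle square in row $2i$ is removed from $e$.
\item To the right of all detours, each forbidden tuple adds a \emph{staircase} to $Z$. Different staircases use disjoint, nonadjacent ranges of columns. A staircase starts in row $0$. Suppose it has reached $(x,2i-2)$, and that the $i$th sequence is $e_1,\dots,e_r$. Put $e_0=D_{i-1}$ and $e_{r+1}=D_i$. For $l=0,\dots,r$, the staircase visits $(x+l,2i-1)$, and this square is also added to $e_l$ and $e_{l+1}$. It then visits $(x+r,2i)$. From row $2g$ it goes straight to the top row, and its square in row $2g+1$ is also added to $D_g$.
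\end{itemize}

List the sheets other than $Z$ as $D_0$, group $1$, $D_1$, \dots, group $g$, $D_g$, with the markers in their fixed order. For two consecutive sheets, the earlier has top row $2i$ and the later has bottom row $2i-1$, for some $i$. Connect them by a strip occupying $(0,2i-1)$ and $(0,2i)$, creased to the earlier sheet along its top edge and to the later sheet along its bottom edge. Label these creases to put the strip above the earlier sheet and below the later one. Crease $Z$ to $D_0$ along the bottom edge of each of its squares in row $0$, with $Z$ above $D_0$ in column $0$ and below it at each staircase.

When unfolded, the listed sheets lie in disjoint horizontal bands joined by the strips, and a mirror image of $Z$ lies below them all. So this is a crease pattern on a connected polyomino. Its ply is at most $4k+2$. Its cell adjacency graph is a minor of a grid with $2g+3$ rows together with one extra vertex, so its treewidth is at most $2g+4$.

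Suppose that the pattern folds, and apply Lemma~\ref{lem:model}. In column $0$, the listed sheets appear in their listed order. To the right of the detours, row $2i$ has a constant order. In it the markers are in their fixed order, $D_{i-1}$ is below the group, and $D_i$ is above it. This is because each of these comparisons propagates from column $0$ along a connected overlap. In column $0$, the sheet $Z$ starts above $D_0$ and continues across every crease of every strip. By (i) and (ii) it lies above each successive strip and sheet, and hence above $D_g$ throughout the top row. Now suppose that all sequences of some forbidden tuple were increasing. Along its staircase $Z$ starts below $D_0$, and whenever it is below $e_l$ it is also below $e_{l+1}$. It would reach the top row below $D_g$, a contradiction.

Conversely, suppose that the groups have orders that avoid all forbidden tuples. In column $0$ use the listed order, with the strips in between and $Z$ on top. Moving right, reinsert each counter at its detour into its correct position among the markers and the counters already moved. In the odd rows, order the sheets other than $Z$ as in the row above. Each staircase has a square in which $e_{l+1}$ is below $e_l$. Neither of these is a divider, so the previous square of the staircase shares only $e_l$ and $Z$ with it, and the next shares only $e_{l+1}$ and $Z$. Put $Z$ between the two sheets in this square, at the bottom in all earlier squares of the staircase, and on top in all later squares and in the top row. Continuing layers then keep their order across every edge. Every crease joins consecutive layers in the labeled order. So the pattern folds.
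\end{proof}

\begin{theorem}
\label{thm:eth}
Under ETH, there is an $\varepsilon>0$ such that flat foldability of labeled crease patterns on polygons with holes cannot be tested in time $(p!)^{\varepsilon w}n^{O(1)}$. This remains true when $w\le6$, and also when $p\le10$.
\end{theorem}

\begin{proof}
Given a formula with $\nu$ variables, apply Lemma~\ref{lem:tracks} with any $g$ and $k$ such that $\nu\le gk\log_2k=O(\nu)$. The pattern has polynomial size, and $(p!)^w=2^{O(gk\log k)}=2^{O(\nu)}$. For small enough $\varepsilon$, the stated running time would contradict ETH. The two special cases come from $g=1$ and from $k=2$, and the other choices give every intermediate balance between ply and treewidth.
\end{proof}

\end{document}
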